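\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\bf\arabic{paraga}.}\ }

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\cZ{\mathcal Z}
\def\cD{\mathcal D}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\textbf{The sharp constant in the exponential stability time of near-integrable Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider analytic perturbations of size $\eps$ of a quasi-convex integrable Hamiltonian with $n\geq 3$ degrees of freedom. We prove that a drift of the actions by $\rho=\eps^b$, $0<b<\frac{1}{2(n-1)}$, takes a time at least $\exp\big((C-o(1))(\rho/\sqrt\eps)^{1/(n-2)}\big)$, with an explicit constant $C$. For the kinetic energy of a flat torus, we construct orbits which drift in this time with the same constant $C$. This gives the exact asymptotics of the logarithm of the shortest time of Arnold diffusion.
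\end{abstract}

\section{Introduction}

Let
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad |f|\leq\eps, \]
be an analytic Hamiltonian in angle-action variables with $n\geq 3$ degrees of freedom, and assume that $h$ is quasi-convex. Arnold (\cite{Arn64}) discovered that the actions may drift for arbitrarily small $\eps$. Nekhoroshev (\cite{Nek77}) showed that they can only do so exponentially slowly:
\begin{equation}\label{nek}
|I(t)-I(0)|\leq c_1\eps^b,\qquad |t|\leq\exp(c_2\eps^{-a}).
\end{equation}

Most of the subsequent work concerns the exponents. Lochak and Neishtadt (\cite{Loc92}, \cite{LN92}) and P\"oschel (\cite{Pos93}) obtained $a=b=\frac1{2n}$. Bounemoura and Marco (\cite{BM11}) noticed that a drifting orbit must cross a resonance, near which it is more stable, and deduced
\[ a=\frac{1-2b}{2(n-1)},\qquad 0<b\leq\frac1{2n}. \]
J.~Zhang and K.~Zhang (\cite{ZZ17}) showed that a fast orbit must even pass near a double resonance, and reached $a=\frac{1-8b}{2(n-2)}$ for $0<b<\frac1{2n+4}$. As $b\to0$, this agrees with the examples of Bessi (\cite{Bes96}, \cite{Bes97}) and K.~Zhang (\cite{Zha11}). Very recently, Yu and Li (\cite{YL26}) proved that for $b=\frac1{2n}$ the optimal exponent is $a=\frac{n-1}{2n(n-2)}$. At this radius, the logarithm of the shortest drift time lies between two unspecified multiples of $\eps^{-a}$.

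Once $a$ is known, the stability time is still only determined up to an arbitrary power, which is governed by $c_2$. Xue (\cite{Xue12}) gave explicit constants for the exponent $\frac1{2n}$, but to our knowledge the best value of $c_2$ has not been found in any case. Our purpose is to find it. We prove~(\ref{nek}) with
\[ a=\frac{1-2b}{2(n-2)},\qquad 0<b<\frac{1}{2(n-1)}, \]
and with an explicit constant $c_2$ (Theorem~\ref{thmA}). We then show that for $h(I)=\frac12|I|^2$ this constant is the best possible, for all such $b$, all $n\geq3$ and all analyticity widths (Theorem~\ref{thmB}). The constant comes from an extremal problem: among bounded holomorphic potentials, find the pendulum whose separatrix leaves the complex strip in the shortest imaginary time.

Several ingredients are borrowed. The reduction to a double resonance follows \cite{BM11} and \cite{ZZ17}. The use of volumes of lattices goes back to \cite{Pos93}. Versions of Lemmas~\ref{local}, \ref{greedy} and~\ref{guide}, with unspecified constants, appear in \cite{YL26}. The principle that the best exponential rate in averaging is read off from the slow flow in complex time is known for one fast frequency (\cite{RS96}, \cite{Tre97}). Our example uses Arnold's mechanism, frequencies in the spirit of \cite{MS02} and \cite{Zha11}, a classical estimate of exponentially small splitting (see \cite{Gel97}), a separatrix map as in \cite{Tre04}, and recurrence of the angles as in \cite{GLS20}. The new work consists in carrying out both halves with no loss in the exponent.

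\section{Main results}

\paraga We denote by $|\,.\,|$ the Euclidean norm. Let $\cZ\subset\R^n$ be a lattice of covolume one, $\cZ^*$ its dual, and $\T^n=\R^n/2\pi\cZ^*$. The Fourier modes are $e^{ik\cdot\theta}$, $k\in\cZ$, and the usual case is $\cZ=\Z^n$. Let $B=B(I_c,R)$ be an open ball of $\R^n$, let $s>0$, and let $|\,.\,|_s$ be the supremum norm of real-analytic functions on the complex domain
\[ \cD_s=\{(\theta,I)\;|\;|\im\theta|<s,\ d(I,B)<s\}. \]
We fix $h=h(I)$ with $|h|_s<\infty$. We assume that $\omega=\nabla h$ does not vanish on $B$ and that, for some $0<m\leq M$,
\begin{equation}\label{QC}\tag{$QC$}
m|x|^2\leq\nabla^2h(I)x\cdot x\leq M|x|^2,\qquad I\in B,\quad x\perp\omega(I).
\end{equation}
The \emph{drift time} $T(\eps,\rho)$ is the infimum of $|t|$ over all $f$ with $|f|_s\leq\eps$, all solutions of $h+f$ with $|I(0)-I_c|\leq R/2+\rho$, and all $t$ such that $|I(t)-I(0)|\geq\rho$. We consider radii $\rho=\rho(\eps)$ such that, as $\eps\to0$,
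\begin{equation}\label{range}\tag{$R$}
\rho\,\eps^{-\frac1{2(n-1)}}\to\infty,\qquad \rho\leq|\log\eps|^{-5}.
\end{equation}

\paraga We now define the constant. For $\sigma>0$ and $0\leq a<1$, set
\[ \cB_\sigma(\varphi)=\prod_{j\in\Z}\tanh^2\frac{\pi(\varphi-2\pi j)}{4\sigma},\qquad
V_{\sigma,a}=\frac{a-\cB_\sigma}{1-a\cB_\sigma}. \]
The function $U_{\sigma,a}(y)=a-V_{\sigma,a}(\pi+iy)$ is positive on $[0,\sigma]$, and we define $v(\sigma)$ by
\begin{equation}\label{defv}
\frac{\sigma}{v(\sigma)}=\min_{0\leq a<1}\int_0^\sigma\frac{dy}{\sqrt{2U_{\sigma,a}(y)}}.
\end{equation}
The integral tends to infinity as $a\to1$, locally uniformly in $\sigma$, so the minimum exists and $v$ is continuous. We shall see that $v(\sigma)\sim\frac{2\sqrt2}{\pi}\sigma e^{-\sigma/2}$ as $\sigma\to\infty$. Finally let
\[ \Upsilon=\max_{k,z}\frac{|k|\,v(s|k|)}{|z|}. \]
Here $k\in\cZ$ and $z\in\cZ^*$ are primitive vectors, $k\cdot z=0$, and $z$ is parallel to $\omega(I)$ for some $I$ with $|I-I_c|\leq R/2$. Such pairs exist, because $\omega/|\omega|$ is an open map by~(\ref{QC}).

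\paraga Our first result is the stability estimate.

\begin{theorem}\label{thmA}
Under conditions~(\ref{QC}) and~(\ref{range}),
\[ \liminf_{\eps\to0}\Big(\frac{\sqrt\eps}{\rho}\Big)^{\frac1{n-2}}\log T(\eps,\rho)\;\geq\; s\sqrt{\frac mM}\,\Big(\frac{\sqrt m}{\Upsilon}\Big)^{\frac1{n-2}}. \]
In particular, let $0<b<\frac1{2(n-1)}$ and let $c$ be smaller than the right-hand side. If $\eps$ is small enough and $|f|_s\leq\eps$, every solution with $|I(0)-I_c|\leq R/2$ satisfies
\[ |I(t)-I(0)|\leq\eps^b,\qquad |t|\leq\exp\Big(c\,\eps^{-\frac{1-2b}{2(n-2)}}\Big). \]
\end{theorem}

In \cite{BM11} the strip is defined by the supremum norm. That strip contains ours, so the theorem applies to the systems considered there. The shape of $B$ and the width of its complex neighbourhood play no role in the proofs.

\paraga Our second result says that the constant cannot be increased.

\begin{theorem}\label{thmB}
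Let $h(I)=\frac12|I|^2$ and $0\notin B$. Under condition~(\ref{range}),
\[ \log T(\eps,\rho)\;\sim\; s\,\Big(\frac{\rho}{\Upsilon\sqrt\eps}\Big)^{\frac1{n-2}}\qquad(\eps\to0). \]
If moreover $\cZ=\Z^n$, $I_c$ lies on a coordinate axis and $s\geq6$, then $\Upsilon=v(s)$, and the same formula holds when $\im\theta$ and the drift are measured in the supremum norm.
\end{theorem}

For angles of period one, as in \cite{BM11}, the condition $s\geq 6$ covers all widths at least $1$. Since $\cZ$ is arbitrary, the theorem applies after a linear change of variables to every positive definite quadratic form of determinant one, the strip being defined by the corresponding flat metric.

Let us state what is not proved here. When $m<M$, we do not claim that the constant of Theorem~\ref{thmA} is optimal. For a fixed radius we only get the lower bound which follows by taking $\rho=|\log\eps|^{-5}$. We do not treat Gevrey perturbations.

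\paraga Throughout the text we write
\[ d=n-2,\qquad \eta=\sqrt\eps,\qquad N=(\rho/\eta)^{1/d}. \]
The first condition in~(\ref{range}) means that $N\rho\to\infty$. The letters $c,C$ denote positive constants independent of $\eps$, and $x\asymp y$ means $cy\leq x\leq Cy$. We write $O^*(x)$ for $O(\eps^{-C}x)$, and $O(\eps^\infty)$ for a quantity smaller than every power of $\eps$.

A sublattice $\Lambda$ is primitive if $\Lambda=\cZ\cap\R\Lambda$. We then denote by $[F]_\Lambda$ the average of $F$ over the translations of the angles by $\Lambda^\perp$, and by $\omega_\Lambda$ the orthogonal projection of a vector $\omega$ on $\R\Lambda$.

\section{The extremal pendulum}

In this section, a \emph{potential} is a real-analytic $2\pi$-periodic function $V$ such that $|V|\leq1$ on the strip $|\im\varphi|<\sigma$. Its maximum on $\R$ is denoted by $\max V$.

\paraga We first show that the potentials $V_{\sigma,a}$ dominate all the others.

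\begin{lemma}\label{schwarz}
The function $U_{\sigma,a}$ is positive and increasing on $[0,\sigma]$. If $V$ is a non-constant potential and $a=\max V$, then $|a-V(\varphi)|\leq U_{\sigma,|a|}(|\im\varphi|)$.
\end{lemma}

\begin{proof}
The map $\tanh(\pi\varphi/4\sigma)$ sends the strip conformally onto the unit disc, so $\cB=\cB_\sigma$ is the Blaschke product with double zeros on $2\pi\Z$. Pairing the factors $j$ and $1-j$ shows that $\cB(\pi+iy)>0$. This quantity increases with $y\in[0,\sigma]$, as does the modulus of each factor. The first assertion follows, since $a-V_{\sigma,a}=(1-a^2)\cB/(1-a\cB)$.

The function $\partial_x\log|\cB(x+iy)|$ is harmonic for $0<x<\pi$, $|y|<\sigma$. It vanishes on the boundary of this rectangle except at the origin, near which it is bounded below. Hence it is non-negative, and $|\cB(x+iy)|\leq\cB(\pi+iy)$.

Finally, $\tilde V=(a-V)/(1-aV)$ is bounded by $1$ and has double zeros on a real translate of $2\pi\Z$. So $|\tilde V(x+iy)|\leq\cB(\pi+iy)$ by the Schwarz lemma, and we conclude using $a-V=(1-a^2)\tilde V/(1-a\tilde V)$.
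\end{proof}

The next lemma gives the meaning of $v(\sigma)$. It is the largest mean speed, in imaginary time, of an orbit which is not above the separatrix.

\begin{lemma}\label{speed}
Let $V$ be a potential and let $\varphi(t)$ be a real solution of $\ddot\varphi=-V'(\varphi)$ with energy $\max V-e$, where $e\geq0$. Then $v_e^2=v(\sigma)^2-2e\geq0$, and $\varphi$ extends holomorphically to the strip $v_e|\im t|<\sigma$, where
\[ |\im\varphi(t)|\leq v_e|\im t|. \]
\end{lemma}

\begin{proof}
We may assume that $V$ is not constant. Let $a=\max V$ and $U=U_{\sigma,|a|}$. Then $2e\leq2U(0)\leq v(\sigma)^2$. If $e=U(0)$ the solution is constant, so assume $e<U(0)$.

For $t\geq0$, let $Y(t)$ be the maximum of $\im\varphi(it)$ over all real solutions with this energy. By time reversal, it is also the maximum of $|\im\varphi(it)|$. The solutions can be continued as long as $Y<\sigma$. The family is invariant under real translations of time, so $\im\dot\varphi(it)=0$ for a maximizing solution. Therefore $\dot\varphi(it)^2=2(a-V)-2e$ is real, and at most $2U(Y)-2e$ by Lemma~\ref{schwarz}. Thus $Y'\leq\sqrt{2U(Y)-2e}$ almost everywhere, and
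\begin{equation}\label{compare}
t\geq\int_0^{Y(t)}\frac{dy}{\sqrt{2U-2e}}\geq\frac{Y(t)}{\sigma}\int_0^\sigma\frac{dy}{\sqrt{2U-2e}}\geq\frac{Y(t)}{v_e}.
\end{equation}
The second inequality holds because $U$ increases. The third is Jensen's inequality for the increasing convex function $x\mapsto x/\sqrt{1-2ex^2}$, applied to $x=(2U)^{-1/2}$.
\end{proof}

\paraga We call \emph{extremal} a potential $V=V_{\sigma,a}$ for which $a$ realizes the minimum in~(\ref{defv}). It is even, and its maximum is non-degenerate and attained only on $2\pi\Z$. Let $\varphi_0$ be its increasing separatrix solution with $\varphi_0(0)=\pi$.

\begin{lemma}\label{poles}
Let $0<\sigma_1<\sigma$ and $\tau=\int_0^{\sigma_1}(2U_{\sigma,a})^{-1/2}dy<\sigma/v(\sigma)$. The only zeros of $\cosh\sigma_1+\cos\varphi_0(t)$ in $|\im t|\leq\tau$ are $\pm i\tau$, and they are simple.
\end{lemma}

\begin{proof}
We have $\varphi_0(it)=\pi+iy(t)$ with $y'=\sqrt{2U_{\sigma,a}(y)}$, so $\pm i\tau$ are simple zeros. At any zero, $\varphi_0\in\pi\pm i\sigma_1+2\pi\Z$. By the first inequality in~(\ref{compare}), there is none with $|\im t|<\tau$. If $u+i\tau$ is a zero, then $\dot\varphi_0$ is real there, and by uniqueness $\re\varphi_0(u+it)$ does not depend on $t$. Hence $\varphi_0(u)=\pi$ and $u=0$.
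\end{proof}

We end with the estimates on $v$ announced above.

\begin{lemma}\label{asymp}
We have $v(\sigma)\sim\frac{2\sqrt2}{\pi}\sigma e^{-\sigma/2}$ as $\sigma\to\infty$. If $s\geq6$ and $x\geq\sqrt2$, then $xv(xs)<v(s)$.
\end{lemma}

\begin{proof}
The $j$-th Fourier coefficient of a potential is at most $e^{-|j|\sigma}$ in modulus, so
\[ U_{\sigma,a}(y)\leq\sum_{j\geq1}2e^{-j\sigma}(1+\cosh jy)\leq\frac{4e^{-\sigma}\cosh^2(y/2)}{1-e^{y-\sigma}}. \]
On the other hand, Lemma~\ref{speed} applied to the separatrix of $\cos\varphi/\cosh\sigma$ gives $\sigma/v(\sigma)\leq\frac\pi2\sqrt{\cosh\sigma}$. Therefore
\[ \int_0^\sigma\frac{\sqrt{1-e^{y-\sigma}}}{\cosh(y/2)}\,dy\leq\frac{2\sqrt2\,\sigma e^{-\sigma/2}}{v(\sigma)}\leq\pi\sqrt{1+e^{-2\sigma}}. \]
Both bounds tend to $\pi$. For $\sigma\geq6$ they lie between $2.4$ and $3.2$ (restrict the integral to $[0,4]$). So $xv(xs)/v(s)\leq\frac43x^2e^{-3(x-1)}<1$.
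\end{proof}

\section{The stability estimate}

The proof of Theorem~\ref{thmA} has two parts. Rough estimates show that a fast orbit follows a resonance of bounded order, stays below its separatrix, and crosses a second resonance. At the crossing point we then average with no loss in the exponent.

\paraga We begin with the rough tools. For real $I_0$, let
\[ \cD(I_0;r,\sigma)=\{|\im\theta|<\sigma,\ |I-I_0|<r\}. \]
In the next two lemmas, $h$ and $f$ are arbitrary real-analytic functions.

\begin{lemma}\label{nf}
Given $\sigma>\delta>0$ and $M_1$, there are $C_0,C,c$ with the following property. Assume $|\nabla^2h|\leq M_1$ and $|f|\leq\eps'\leq r^2$ on $\cD(I_0;r,\sigma)$. Let $\Lambda$ be primitive, let $K\geq C_0$, and assume
\[ |k\cdot\nabla h(I_0)|\geq C_0Kr,\qquad k\in\cZ\setminus\Lambda,\quad|k|\leq K. \]
Then there is a real symplectic embedding $\Phi$ of $\cD(I_0;r/2,\sigma-\delta)$ such that
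\[ (h+f)\circ\Phi=h+g+f_*,\quad g=[g]_\Lambda,\quad|g-[f]_\Lambda|\leq C\eps'/K,\quad|f_*|\leq C\eps'e^{-cK}. \]
It moves the actions by at most $C\eps'/(Kr)$ and the angles by at most $C\eps'/(Kr^2)$.
\end{lemma}

\begin{proof}
This is the normal form lemma of \cite{Pos93} with a smaller loss in the angles, and we recall the argument. We use the norms $\|F\|=\sum_ke^{\sigma'|k|}\sup|F_k|$; for $\sigma'=\sigma-\delta/4$ we have $\|f\|\leq C\eps'$. If $C_0\geq2M_1$, the divisors are at least $C_0Kr/2$ on the complex ball. So the modes $k\notin\Lambda$, $|k|\leq K$ of a term $F$ are removed by the time-one map of a function $\chi$ with $\|\chi\|\leq2\|F\|/(C_0Kr)$.

A first such step, with losses $\delta/4$ and $r/4$, gives $h+[f]_\Lambda+f_1$ with $\|f_1\|\leq C\eps'/K$. We then make $j_*=\lfloor c'K\rfloor$ steps with losses $\delta/(2j_*)$ and $r/(4j_*)$. Here $c'$ is so small that the modes $|k|>K$ gain a factor $1/4$ at each step. At step $j$ the Hamiltonian is $h+[f]_\Lambda+g_j+f_j$, with $g_j=\sum_{i<j}[f_i]_\Lambda$ and $\|g_j\|+\|f_j\|\leq C\eps'/K$.

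By the Cauchy estimates, the bracket with $\chi$ multiplies norms by at most $CK^2\|\chi\|/r$. For $[f]_\Lambda$, which is defined on the initial domain, the factor is only $CK\|\chi\|/r$. The Lie series thus gives
\[ \|f_{j+1}\|\leq\Big(\frac14+\frac{C\eps'}{C_0r^2}\Big)\|f_j\|\leq\frac12\|f_j\| \]
for large $C_0$. The bounds on $\Phi$ follow by summing the displacements.
\end{proof}

We say that a frequency $\omega$ is of \emph{type $(\Lambda,D,K)$} if $\Lambda$ is primitive and
\[ |\omega_\Lambda|\leq D,\qquad|k\cdot\omega|\geq KD\quad\text{for }k\in\cZ\setminus\Lambda,\ |k|\leq K. \]
It is then also of type $(\Lambda,CD,K/C)$ for $C\geq1$. So constant factors in the hypotheses of the next lemma are harmless.

\begin{lemma}\label{local}
Given $\sigma,m_1,M_1>0$, there is $C_1$ such that the following holds for each fixed $A\geq8C_1$, when $D$ and $1/K$ are small. Let $\nabla h(I_0)$ be of type $(\Lambda,D,K)$. On $\cD(I_0;AD,\sigma)$, assume that $|\nabla h|,|\nabla^2h|\leq M_1$ and $|f|\leq D^2$. Assume also that $\nabla^2h(I)x\cdot x\geq m_1|x|^2$ for real $I$ and $|x\cdot\nabla h(I_0)|\leq m_1|x|$. Then a solution with $|I(0)-I_0|\leq D$ satisfies
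\[ |I(t)-I_0|\leq C_1D,\qquad|t|\leq e^{cK}. \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{nf} with $r=AD$ and the cut-off $K/(C_0A)$. The actions are moved by $O(D/K)$. In the new variables, write $I(t)-I(0)=x+x'$ with $x\in\R\Lambda$ and $x'\perp\Lambda$. As long as $|x'|\leq D^2$, conservation of energy gives
\begin{equation}\label{confine}
\tfrac{m_1}2|x|^2-CD|x|\leq h(I(0)+x)-h(I(0))\leq CD^2,
\end{equation}
with $C$ independent of $A$, and hence $|x|\leq C'D$. Since $|\dot x'|\leq CD^2e^{-2cK}$ for some $c>0$, this is the case for $|t|\leq e^{cK}$.
\end{proof}

\paraga The geometric part rests on the following lemma, whose first assertion involves no loss. Let $|\omega|\asymp1$. Let $q$ be a quadratic form with kernel $\R\omega$, comparable to $|\,.\,|^2$ on $\omega^\perp$. For $0<u\leq1$, set
\[ Q(x)=q(x)+(x\cdot\omega)^2/u^2. \]
We denote by $\vol_Q\Lambda$ the covolume of $\Lambda$ in $\R\Lambda$ for this metric. Thus $\vol_Q\cZ=\sqrt{\det q|_{\omega^\perp}}\;|\omega|/u$.

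\begin{lemma}\label{greedy}
Let $\Lambda_0\subset\cZ$ have rank $j<n$, and let $1\leq K^{n-j}\leq\vol_Q\cZ/\vol_Q\Lambda_0$. Then there is a primitive $\Lambda\supset\Lambda_0$ of rank less than $n$ such that
\begin{equation}\label{far}
\mathrm{dist}_Q(k,\R\Lambda)\geq K,\qquad k\in\cZ\setminus\Lambda.
\end{equation}
Moreover $D=u+|\omega_\Lambda|$ is at most $C/K$, and $\omega$ is of type $(\Lambda,D,cK)$.
\end{lemma}

\begin{proof}
Start with $\Lambda=\cZ\cap\R\Lambda_0$. If some $k$ violates~(\ref{far}), replace $\Lambda$ with $\cZ\cap(\R\Lambda+\R k)$. This multiplies the volume by less than $K$. Hence the process stops before rank $n$, with $\vol_Q\Lambda\leq\vol_Q\cZ/K\leq C/(Ku)$. Since $Q(x)\asymp|x|^2+(x\cdot\omega)^2/u^2$, we also have $\vol_Q\Lambda\geq cD/u$. So $D\leq C/K$.

Let $k\notin\Lambda$ and $|k|\leq cK$. If $|\omega_\Lambda|\leq u$, then $Q(k)\geq K^2$ gives $|k\cdot\omega|\geq Ku/2$. Otherwise let $x=(k\cdot\omega)\omega_\Lambda/|\omega_\Lambda|^2$. Then $q(k-x)=Q(k-x)\geq K^2$, so $|x|\geq cK$. In both cases $|k\cdot\omega|\geq cKD$.
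\end{proof}

\paraga We now describe fast orbits. For the rest of this section we consider a sequence $\eps\to0$, perturbations with $|f|_s\leq\eps$, and solutions on $[0,T]$ with $|I(0)-I_c|\leq R/2+\rho$ and
\[ |I(t)-I(0)|\leq\rho=|I(T)-I(0)|,\qquad\log T=O(N). \]
Negative times are treated in the same way. We pass to subsequences freely. In particular $I(0)\to I_\infty$, and $f/\eps\to f_\infty$ locally uniformly. We write $\omega_\infty=\omega(I_\infty)$ and $h''_\infty=\nabla^2h(I_\infty)$.

The following two situations cannot occur at any point of the orbit, even after a local symplectic change of variables which moves the actions by $o(\rho)$.
\begin{itemize}
\item[(A)] Lemma~\ref{local} applies with $K/N\to\infty$ and $D=O(1/K)$.
\item[(B)] The point has action $I_0$, and $H=h'(I)+O(\eps^\infty)$ on $\cD(I_0;\eps,\sigma)$ for a fixed $\sigma$. Here $\nabla h'\to\omega_\infty$, and $\nabla^2h'$ is bounded and at least $h''_\infty-o(1)$ at real points.
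\end{itemize}
Indeed, in case (A) the drift on $[0,T]$ would be $o(\rho)$, because $N\rho\to\infty$. Case (B) implies (A), by Lemma~\ref{greedy} with $\Lambda_0=\{0\}$, $u=\eps^{2n}$ and $K\asymp\eps^{-2}$.

Set $L=|\log\eps|^{6/5}$, so that $e^{-cL}=O(\eps^\infty)$ and $L^4\rho\to0$.

\begin{lemma}\label{guide}
There is a primitive $k$ with $|k|\leq L$ such that, for all $t\in[0,T]$, we have $|k\cdot\omega(I(t))|\leq L^2\eta$, and $|k'\cdot\omega(I(t))|>L^2\eta$ for all $k'\in\cZ\setminus\Z k$ with $|k'|\leq L$.
\end{lemma}

\begin{proof}
Say that $k\neq0$ is resonant at time $t$ if $|k|\leq L$ and $|k\cdot\omega(I(t))|\leq L^2\eta$. Two independent resonant vectors would generate a lattice of volume $O(L^4)$ for $u=\eta$. Lemma~\ref{greedy} with $K^d\asymp1/(\eta L^4)$ would then give (A). If there were no resonant vector, Lemma~\ref{nf} with $\Lambda=\{0\}$, $K=L$ and $r=\eta L/C_0$ would give (B), since $\eps/r^2\to0$.

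So at each time exactly one primitive vector is resonant, up to sign. The corresponding sets of times are closed and disjoint, and $[0,T]$ is connected.
\end{proof}

We may thus apply Lemma~\ref{nf} at any $I(t)$, with $\Lambda=\Z k$, $K=L$ and $r=\eta L/C_0$. The actions are moved by $O(\eta/L^2)$ and the angles by $o(1)$. Separating the mean of $g$, we get on $\cD(I(t);r/4,s/2)$
\begin{equation}\label{simple}
H\circ\Phi=h'(I)+\tilde g(k\cdot\theta,I)+O(\eps e^{-cL}),
\end{equation}
where
\[ \nabla h'-\nabla h=O(\eta/L^2),\qquad\nabla^2h'-\nabla^2h=o(1),\qquad\tilde g=O(\eps e^{-c|k|}). \]
If $k$ is constant along the sequence, we define $V$ by $V(k\cdot\theta)=[f_\infty]_{\Z k}(\theta,I_\infty)$. It is a potential on the strip of width $s|k|$.

\begin{lemma}\label{below}
Uniformly in $t$, we have $k\cdot\omega(I(t))=O(\eta/|k|)$. If $k$ is constant, we also have
\[ \frac{(k\cdot\omega(I(t)))^2}{2\eps\,h''_\infty k\cdot k}+V(k\cdot\theta(t))\leq\max V+o(1). \]
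\end{lemma}

\begin{proof}
Suppose that one assertion fails along a sequence of times. We shall solve
\begin{equation}\label{HJ}
(h'+\tilde g)\big(\varphi,P+w(\varphi,P)\,k/|k|\big)=\bar h(P),
\end{equation}
with $w$ periodic and of mean zero in $\varphi$. The generating function $P\cdot\theta+|k|^{-1}\int_0^{k\cdot\theta}w\,d\varphi$ will then transform~(\ref{simple}) into situation (B).

Suppose first that $\nu=|k\cdot\omega(I(t))|/|k|\gg\eta/|k|^2$. Choose $r'$ with $\eta/|k|^2\ll r'\ll\min(\nu,r)$. On the ball of radius $r'$, the derivative of $h'$ along $k/|k|$ is $\pm\nu(1+o(1))$, and $\tilde g=o(r'^2)$. The implicit function theorem solves~(\ref{HJ}) on the ball of radius $r'/2$, with $w=o(r')$ and $\bar h-h'=o(r'^2)$. The angles are moved by $o(1)$ on a fixed strip, and $\nabla^2\bar h-\nabla^2h'=o(1)$. This is (B).

Suppose now that $k$ is constant and the second assertion fails. Put $I=I(t)+\eta J$. Up to a function of $J$ which is invariant under translations along $k$, the function $(h'+\tilde g)/\eps$ converges to $\frac12p^2+V(\varphi)$. Here $p$ is the limit of $k\cdot\omega(I)/(\eta\sqrt{h''_\infty k\cdot k})$, an affine function of $J$. The limit point has energy $E>\max V$. So the limit of~(\ref{HJ}) is solved, on a thin strip and a small ball, by $p=\pm\sqrt{2(E-V)}$, with $E$ a function of the mean $\langle p\rangle$. As $p\neq0$, this defines a change of variables, which persists for small $\eps$ by the implicit function theorem. By Jensen's inequality,
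\[ \frac{d^2E}{d\langle p\rangle^2}=\frac{\langle|p|^{-3}\rangle}{\langle|p|^{-1}\rangle^{3}}\geq1. \]
Hence $\nabla^2\bar h\geq h''_\infty-o(1)$, and we are again in situation (B).
\end{proof}

Next comes a sharp form of the crossing argument of \cite{BM11}.

\begin{lemma}\label{cross}
Fix $l\in\cZ$ with $\lambda=l\cdot\omega_\infty/|\omega_\infty|>0$. Let $\bar I(t)=I(t)+O(\eta)$ be a continuous curve. Then there are $t_0\in[0,T]$ and $k'\in\cZ\setminus\Z k$ such that
\[ k'\cdot\omega(\bar I(t_0))=0,\qquad|k'|\leq(1+o(1))\frac{\lambda|\omega_\infty|}{m\rho}. \]
\end{lemma}

\begin{proof}
Let $x,x'$ be the unit vectors along $\omega(\bar I(0))$ and $\omega(\bar I(T))$. Conservation of energy gives $\omega_\infty\cdot(\bar I(T)-\bar I(0))=o(\rho)$. By~(\ref{QC}), we get $x'-x=\varrho\xi+O(\varrho^2)$, where $\xi\perp x$ is a unit vector, $\varrho\to0$ and $\varrho\geq(1-o(1))m\rho/|\omega_\infty|$.

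Given $\delta>0$, choose $k'=(1+\delta)\lambda\xi/\varrho+O(1)$ in $\cZ$. After adding a bounded multiple of $l$, we have $-l\cdot x\leq k'\cdot x\leq0$. Then $k'\cdot x'\geq\delta\lambda-o(1)>0$, which gives $t_0$. Since $k\cdot(x'-x)=O(\eta|k|)$, the vectors $k$ and $k'$ are asymptotically orthogonal. Finally let $\delta$ tend to $0$ slowly.
\end{proof}

\begin{lemma}\label{bounded}
The vector $k$ remains bounded.
\end{lemma}

\begin{proof}
Suppose $|k|\to\infty$. Apply Lemma~\ref{cross} with $\bar I=I$, and Lemma~\ref{greedy} at $\omega(I(t_0))$ with $\Lambda_0=\Z k+\Z k'$ and $u=\eta|k|^{-3/2}$. By Lemma~\ref{below}, $\vol_Q\Lambda_0=O(|k|/\rho)$, so we can take $K^d\asymp N^d|k|^{1/2}$.

If $D\geq\eta$, Lemma~\ref{local} applies to $H$. If $D<\eta$, it applies to~(\ref{simple}). Indeed the perturbation is then $O(\eps e^{-c|k|})=o(u^2)$, and actions and frequencies have been moved by $O(\eta/L^2)=o(u)$. In both cases we get (A).
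\end{proof}

\paraga We can now set up the sharp step. The vector $k$ is constant, and $k\cdot\omega_\infty=0$. Put $v=v(s|k|)$. If $\omega_\infty$ is parallel to a primitive $z\in\cZ^*$, we take $\lambda=1/|z|$ in Lemma~\ref{cross}. Otherwise $\lambda$ can be taken arbitrarily small. In both cases we may assume $\lambda|k|v\leq\Upsilon$.

Define $\bar I(t)\in I(t)+\R k$ by $k\cdot\omega(\bar I(t))=0$ and $\bar I(t)-I(t)=O(\eta)$, and apply Lemma~\ref{cross}. Let $I_0=\bar I(t_0)$ and $\omega=\omega(I_0)$, so that $k\cdot\omega=k'\cdot\omega=0$. Let $q$ coincide with $\nabla^2h(I_0)$ on $\omega^\perp$, and take $u=v\eta$. If $q_1,q_2$ are the two largest eigenvalues of $q$, then $\vol_Q(\Z k+\Z k')\leq\sqrt{q_1q_2}\,|k||k'|$. The ratio of volumes in Lemma~\ref{greedy} is therefore at least $m^{(n-3)/2}|\omega|/(u|k||k'|)$. We obtain $\Lambda\ni k$ and $D=v\eta+|\omega_\Lambda|=O(1/K)$ satisfying~(\ref{far}), with
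\begin{equation}\label{defK}
K^d=(1-o(1))\,m^{\frac{n-1}2}\frac{\rho}{\Upsilon\eta}.
\end{equation}

Let $H_*$ be the energy of the orbit. We replace $H$ with $(1+\ell\cdot(I-I_0))(H-H_*)$, choosing the vector $\ell$ so that $\nabla^2h(I_0)+\ell\otimes\omega+\omega\otimes\ell=q$. This only changes the time along the orbit, by a factor $1+o(1)$. The new integrable part $(1+\ell\cdot(I-I_0))(h-h(I_0))$ has gradient $\omega$ and Hessian $q$ at $I_0$. Since $h(I_0)-H_*=O(\eps)$, near $I_0$ the new perturbation equals $f$ plus a constant $O(\eps)$, up to $o(\eps)$.

Fix a small $\delta>0$ and a large $A$. Lemma~\ref{nf}, with $r=AD$ and a cut-off $\asymp K$, brings the Hamiltonian to the form
\[ H_0+f_*,\qquad H_0=[H_0]_\Lambda,\qquad f_*=O(e^{-c_0K}), \]
on $\cD(I_0;AD/2,s-\delta)$, for some $c_0>0$. It moves the actions by $o(\eta)$ and the angles by $o(1)$. Let $\cO$ be the maximal arc of the transformed orbit, around $t_0$, on which the $\Lambda^\perp$-component of the action stays within $\eps^2$ of its value at $t_0$. By~(\ref{confine}), $|I-I_0|\leq C_1D$ on $\cO$, with $C_1$ independent of $A$.

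Let $\phi^t$ be the flow of $H_0$. For $S\geq0$, let $\cO_S$ be the set obtained from the real $\eps$-neighbourhood of $\cO$ by applying $\phi^t$, $|t|\leq S/D$, and translations of the angles by $\Lambda^\perp$.

Write vectors as $\beta=t_\beta\omega+b$ with $b\perp\omega$. The dual form of $Q$ is $Q^*(\beta)=t_\beta^2u^2+q^*(b)$, where $q^*$ is the dual of $q$ on $\omega^\perp$. Set
\[ \mathcal E=\{\beta\perp\Lambda\;|\;Q^*(\beta)\leq(s-3\delta)^2/M\},\qquad W=(s-3\delta)K/\sqrt M. \]
By duality, (\ref{far}) says that
\begin{equation}\label{dual}
\text{for each }\gamma\in\cZ\setminus\Lambda\text{ there is }\beta\in\mathcal E\text{ with }\gamma\cdot\beta\geq W.
\end{equation}
For $\beta\in\mathcal E$ we have $t_\beta\omega_\Lambda=-b_\Lambda$, hence $t_\beta=O(1/D)$. Let $\Psi_\beta^\zeta$ be the flow of
\[ X_\beta=t_\beta H_0-\beta\cdot(I-I_0). \]
For real $\zeta$, it is $\phi^{t_\beta\zeta}$ followed by the translation by $-\zeta\beta$. The next lemma is the place where the value of $v$ matters.

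\begin{lemma}\label{complex}
For fixed $S$ and small $\eps$, the set $\cO_S$ is well defined, and
\[ \Psi_\beta^{iy}(\cO_S)\subset\cD(I_0;AD/4,s-2\delta),\qquad\beta\in\mathcal E,\quad-1\leq y\leq1. \]
\end{lemma}

\begin{proof}
Put $J=(I-I_0)/D$ and assume $\eta/D\to\kappa\in[0,1/v]$. If $\kappa>0$, Lemma~\ref{guide} shows that the vectors of $\Lambda$ of length at most $L$ are multiples of $k$. So in all cases, up to a constant and uniformly on the complex domain,
\[ H_0/D^2=\omega\cdot J/D+\tfrac12q(J)+\kappa^2V(k\cdot\theta)+o(1). \]
Write $J=pk/\sqrt{q(k)}+J'$, with $J'$ $q$-orthogonal to $k$. Set $\varphi=k\cdot\theta$ and
\[ E=\tfrac12p^2+\kappa^2(V(\varphi)-\max V). \]
As $k\cdot\omega=0$, the quantities $E$ and $J'$ change by $o(1)$ under $\phi^t$ for $|t|\leq S/D$. They are invariant under translations by $\Lambda^\perp$. In particular $\cO_S$ is well defined.

By continuous dependence, it suffices to consider a convergent sequence of points of $\cO_S$ in the variables $(\theta,J)$, with $b$ convergent and $t_\beta D\to\tau$, and to study the limit flow. We keep the same letters for the limits. As $b\cdot k=0$, the function $X_\beta/D$ converges, up to a constant, to
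\[ X=\tau\big(E+\tfrac12q(J')\big)-b\cdot J'. \]
We claim that at the limit point
\begin{equation}\label{two}
E\leq0,\qquad\tau X\leq0.
\end{equation}
It is enough to check this for limits of points of $\cO$. There $\omega\cdot J\to0$ by conservation of energy, so $k\cdot\omega(I)/D\to\sqrt{q(k)}\,p$. The first inequality is then Lemma~\ref{below}, which gives $p=0$ if $\kappa=0$. Moreover $X_\beta$ varies by $o(D)$ along $\cO$, and at time $t_0$ we have $J'=0$ in the limit. Hence $\tau X=\tau^2E(t_0)\leq0$.

Under the flow of $X$ at time $iy$, the vector $J'$ is constant and
\[ \im\theta=y(\tau\,qJ'-b)+(\im\varphi)\,\frac{qk}{q(k)}, \]
where $q$ also denotes the symmetric matrix of the form. The two terms are $q^*$-orthogonal. After rescaling, Lemma~\ref{speed} gives
\[ (\im\varphi)^2\leq y^2\tau^2q(k)(\kappa^2v^2+2E). \]
The lemma applies because $|\tau|\kappa v\sqrt{q(k)}<s|k|$, and the bound is trivial if $\kappa=0$. Using~(\ref{two}), we get
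\begin{align*}
q^*(\im\theta)&\leq\tau^2q(J')-2\tau b\cdot J'+q^*(b)+\tau^2(\kappa^2v^2+2E)\\
&=2\tau X+q^*(b)+\tau^2\kappa^2v^2\;\leq\;(s-3\delta)^2/M.
\end{align*}
So $|\im\theta|\leq s-3\delta$. Finally $|p|^2\leq8\kappa^2$ by conservation of $E$, so $|J|$ is bounded independently of $A$.
\end{proof}

\paraga The remainder $f_*$ is already exponentially small. Finitely many further steps will therefore be enough to reach the best rate, and losses by powers of $\eps$ do not matter.

\begin{lemma}\label{sharp}
There is a real symplectic change of variables near $\cO$, which is $O(\eps^\infty)$-close to the identity, after which the $\Lambda^\perp$-component of the action has time derivative $O^*(e^{-W+\delta K})$.
\end{lemma}

\begin{proof}
Say that a function $F$ has \emph{order} $a\geq0$ if the following holds for all fixed $S$ and $j$, uniformly in $\beta\in\mathcal E$. The map $\zeta\mapsto F\circ\Psi_\beta^\zeta$ extends holomorphically from $[-1,1]$ to the square $|\re\zeta|,|\im\zeta|\leq1$, with norm $O^*(e^{-aK})$ in $C^j(\cO_S)$. Say that $F$ is \emph{negligible} if each of its derivatives is $O^*(e^{-W+\delta K})$ near $\cO$.

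In the variables $(\theta,J)$, the flows involved run for a bounded time along vector fields with bounded derivatives. So $f_*$ has order $c_0$, by Lemma~\ref{complex}. The order is preserved by translations by $\Lambda^\perp$ and by $\phi^t$ for $t=O(1/D)$, since these commute with $\Psi_\beta^\zeta$. Orders add under Poisson brackets, since $\Psi_\beta^\zeta$ is symplectic.

Discarding a negligible term, we assume that $f_*$ is a trigonometric polynomial of degree at most $K^2$. Each function below is then a sum of $O^*(1)$ components $F_\gamma$ of the same order, with $\gamma\in\cZ/\Lambda$ and $F_\gamma(\theta+\xi,I)=e^{i\gamma\cdot\xi}F_\gamma(\theta,I)$ for $\xi\perp\Lambda$.

Let $G(t)$ be the multiple of $\exp(-\delta_1KD^2t^2)$ with integral one on $|t|\leq S_1/D$. Integrals in $t$ are taken over this interval. If $F$ has order $a$ and $[F]_\Lambda=0$, put
\[ \chi=-\int G(t)\int_0^tF\circ\phi^{t'}dt'\,dt,\qquad\bar F=\int G(t)\,F\circ\phi^t\,dt. \]
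Both have order $a$, and $\{H_0,\chi\}=\bar F-F$.

We claim that $\bar F$ is negligible, if $\delta_1$ is small and $S_1$ is large. Consider one component $F_\gamma$, take $\beta$ from~(\ref{dual}), and set
\[ w(t,\zeta)=G(t+t_\beta\zeta)\,e^{i\zeta\gamma\cdot\beta}\,F_\gamma\circ\Psi_\beta^\zeta\circ\phi^t. \]
For real $\zeta$, this is a function of $t+t_\beta\zeta$. So $\partial_\zeta w=t_\beta\partial_tw$ on the whole square, and
\[ \bar F_\gamma=\int w(t,0)\,dt=\int w(t,i)\,dt-t_\beta\int_0^i\big[w(t,\zeta)\big]_{t=-S_1/D}^{t=S_1/D}\,d\zeta. \]
Since $t_\beta D=O(1)$, the first term is $O^*(e^{-W+C\delta_1K})$ and the second is $O^*(e^{-\delta_1K(S_1^2-C)})$, with all derivatives. This proves the claim.

Suppose now that, up to a negligible term, the Hamiltonian is $H_0+g_j+F_j$, where $g_j=[g_j]_\Lambda$ has order $c_0$ and $F_j$ has order $jc_0$. This holds for $j=1$. Construct $\chi$ from $F_j-[F_j]_\Lambda$, and compose with its real time-one map. Expand by Taylor's formula to a fixed order, so large that the remainder is negligible. We obtain the same form with $g_{j+1}=g_j+[F_j]_\Lambda$. The term $F_{j+1}$ is a finite sum of iterated brackets with $\chi$ of $\{H_0,\chi\}$, $g_j$ and $F_j$, so it has order $(j+1)c_0$. As $W=O(K)$, the term $F_j$ is negligible after a bounded number of steps. Finally, $H_0+g_j$ preserves the $\Lambda^\perp$-component of the action.
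\end{proof}

\paraga It remains to collect the estimates.

\begin{proof}[Proof of Theorem~\ref{thmA}]
If the theorem fails, there is a sequence of solutions as in paragraph~3, for which $\log T/N$ converges to a number smaller than the stated constant. By~(\ref{defK}), this constant is the limit of $sK/(N\sqrt M)$. So $T\leq e^{W-2\delta K}$ if $\delta$ has been chosen small enough.

By Lemma~\ref{sharp}, the $\Lambda^\perp$-component of the action then varies by $O(\eps^\infty)$ along $\cO$. Hence $\cO$ is the whole orbit, and $\rho=O(D)=O(1/N)$. This contradicts $N\rho\to\infty$.
\end{proof}

\section{The unstable example}

In this section $h(I)=\frac12|I|^2$. Let $(k,z)$ realize the maximum $\Upsilon$, and let $I_*$ be parallel to $z$, with $|I_*-I_c|\leq R/2$. We fix a small $\delta>0$ and set
\[ v=v(s|k|),\qquad K=\Big(\frac{\rho}{\Upsilon\eta}\Big)^{1/d}. \]
We shall construct an orbit which drifts by $\rho$ in a time $\exp((s+O(\delta))K)$. The perturbation has three terms: an extremal pendulum, one harmonic which splits its separatrices, and much smaller harmonics which steer the actions.

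\paraga We first choose the path in frequency space. The lattice $\cZ\cap z^\perp$ has covolume $|z|$. Fix a basis $l_0=k,l_1,\dots,l_d$ of it, and let $o_0,\dots,o_d$ be its Gram--Schmidt orthonormalization. Put $\gamma_0=l_1$. For $1\leq j<d$, choose
\[ \gamma_j\in l_{j+1}+\Z l_0+\dots+\Z l_j,\qquad\gamma_j=Ko_j+O(1). \]
Then $k,\gamma_0,\dots,\gamma_{d-1}$ is again a basis. Let $o_*$ be the unit vector orthogonal to $z,k,\gamma_1,\dots,\gamma_{d-1}$ with $\gamma_0\cdot o_*>0$. Computing the covolume gives $\gamma_0\cdot o_*\sim|z|/(|k|K^{d-1})$. The path is
\[ \Omega(r)=\frac1{|k|\eta}\Big(\sqrt{1-r^2/|I_*|^2}\;I_*+r\,o_*\Big),\qquad\delta\rho\leq r\leq(1+2\delta)\rho. \]
It lies on a sphere of $k^\perp$. Let $\mathcal U$ be its $\eps$-neighbourhood in $k^\perp$. For $\Omega$ within $\eps$ of $\Omega(r)$,
\begin{equation}\label{nu}
\nu:=\gamma_0\cdot\Omega\sim\frac r\rho\,\frac{Kv}{|k|}.
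\end{equation}

Fix a basis $k_1=k$, $k_2=\gamma_0$, $k_3,\dots,k_n$ of $\cZ$. Let $\ell=C\eta^{-1/(n-1)}$ with $C$ large; by~(\ref{range}), $\ell=o(K)$. Let $\mathcal G$ consist of $\gamma_1,\dots,\gamma_{d-1}$ and of the non-zero vectors of $\Z k_2+\dots+\Z k_n$ of length at most $\ell$. We say that $\gamma\in\mathcal G$ is \emph{active} at $\Omega$ if $|\gamma\cdot\Omega|\leq\ell$. Let $E=\{k,\gamma_0\}^\perp$.

\begin{lemma}\label{span}
For each $\Omega\in\mathcal U$ and each unit vector $\xi\in E$, there is an active $\gamma$ with $|\gamma\cdot\xi|\geq cK^{1-d}$.
\end{lemma}

\begin{proof}
The vectors $\gamma_1,\dots,\gamma_{d-1}$ are active. As $|\Omega|=O(1/\eta)$, Minkowski's theorem in $\Z k_2+\dots+\Z k_n$ gives an active $\gamma$ with $|\gamma|\leq\ell$.

Suppose that $\gamma\perp z$. Its coordinate along $\gamma_0$ then vanishes, by~(\ref{nu}). Its coordinates along $\gamma_1,\dots,\gamma_{d-1}$ vanish too, because $|\gamma|=o(K)$. So $\gamma\in\Z k$, which is false. Therefore $|\det(k,\gamma_0,\dots,\gamma_{d-1},\gamma)|\geq1$. We conclude by expanding this determinant in an orthonormal basis containing $\xi$.
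\end{proof}

\paraga We now define the Hamiltonian. Let $q=\lceil\eps^{-3}\rceil$. Choose $w=k/|k|^2+O(1/q)$ such that
\[ k\cdot w=1,\qquad q\,k_2\cdot w\in\Z,\qquad q\,k_j\cdot w\in\Z+q^{2-j}\quad(3\leq j\leq n). \]
Expanding $j$ in base $q$, one sees that
\begin{equation}\label{dense}
\{2\pi jqw\;|\;1\leq j\leq q^d\}\ \text{ is $O(1/q)$-dense in }\ \{\theta\in\T^n\;|\;k\cdot\theta=\gamma_0\cdot\theta=0\}.
\end{equation}
This slight tilt of the pendulum will let us control the phases even at resonant frequencies. With $\Pi$ the orthogonal projection on $k^\perp$, put
\[ \varphi=k\cdot\theta,\qquad x=\theta-\varphi w,\qquad p=\frac{|k|}{\eta}\,w\cdot I,\qquad\Omega=\frac{\Pi I}{|k|\eta}. \]
Then $I\cdot d\theta=\frac\eta{|k|}(p\,d\varphi+|k|^2\Omega\cdot dx)$.

Choose $s|k|<\sigma_1<\sigma_2$ with $\sigma_2/v(\sigma_2)\leq(1+\delta)s|k|/v$. Let $V$ be an extremal potential for the width $\sigma_2$, and let $\varphi_0$ and $\tau$ be as in Lemma~\ref{poles}. By~(\ref{nu}), $\tau\nu\leq(1+4\delta)sK$ on $\mathcal U$. Set
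\[ \mu=e^{-\delta K},\qquad\mu'=\mu^2e^{-(1+4\delta)sK}. \]
Fix an integer $j_1$ with $\mu^{j_1}\leq\mu'$, and then a large integer $j_0$, both independent of $\eps$. Let $\mathcal F$ be the Fej\'er kernel of degree $\lceil\sqrt{\ell K}\rceil$ and integral one. We define
\begin{align*}
H&=\eps\Big(\tfrac12p^2+V(\varphi)+\tfrac12|k|^2|\Omega|^2+P\Big),\\
P&=\Big(p\sin\frac\varphi2\Big)^{2j_0}\Big(\mu\,\frac{\cos(\gamma_0\cdot\theta)}{\cosh\sigma_1+\cos\varphi}+\mu'\,\mathcal F(\varphi-\pi)\sum_{\gamma\in\mathcal G}\cos(\gamma\cdot\theta)\Big).
\end{align*}
On $\cD_s$, the quadratic part of $H$ is $h+O(\eps^3)$. Moreover $|V|\leq1-c$ there by the maximum principle, and $P=O^*(\mu+\mu'e^{sK+o(K)})$. Thus $|H-h|_s\leq\eps$ for small $\eps$. From now on, time is multiplied by $|k|\eta$, so that $\dot x=\Omega$.

\paraga Let us construct the separatrix map. Let $e=\frac12p^2+V-\max V$. For small $e$, let $(\varphi,p)(t,e)$ be the pendulum solution of energy $e$ with $\varphi(0,e)=\pi$ and $p(0,e)>0$. Let $t_*(e)$ be the first positive zero of $p\sin(\varphi/2)$, with $t_*(0)=\infty$. The saddle being non-degenerate, we have
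\[ t_*(e)\asymp\log\frac1{|e|},\qquad|t_*'(e)|\asymp\frac1{|e|},\qquad\Big|p\sin\frac\varphi2\Big|\leq Ce^{-c|t|}\ \text{ for }|t|\leq t_*(e). \]

A \emph{swing} is a maximal piece of orbit of $H$ on which $p\sin(\varphi/2)\neq0$. Its sign $\varsigma=\pm1$ is that of $p$. On a swing we use $(t,e)$ as canonical coordinates for the pendulum, and we write
\[ \theta=\vartheta+t\Omega+\varsigma(\varphi(t,e)-\pi)w,\qquad\vartheta\in\Sigma=\{\theta\in\T^n\;|\;k\cdot\theta=\pi\}. \]
Thus $x$ equals $\vartheta+t\Omega$, up to a constant. We regard $P$ as a function of $(t,e,x)$, and extend it by zero for $|t|\geq t_*(e)$. The derivatives of $(\varphi,p)(t,e)$ grow at most exponentially in $t$. So for $j_0$ large, the extension is of class $C^{j_1+3}$, with derivatives $O^*(\mu)e^{-2|t|}$. With $\Delta=1+\partial_eP$, the equations of motion are
\begin{equation}\label{ode}
\frac{de}{dt}=-\frac{\partial_tP}\Delta,\qquad\frac{d\Omega}{dt}=-\frac{\partial_xP}{|k|^2\Delta},\qquad\frac{d\vartheta}{dt}=-\frac{\partial_eP}\Delta\,\Omega-t\frac{d\Omega}{dt}.
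\end{equation}
Integrating from $-\infty$ to $+\infty$ defines a map $(e,\Omega,\vartheta)\mapsto(e^+,\Omega^+,\vartheta^+)$, which is $O^*(\mu)$-close to the identity in $C^2$.

Solutions cross $t=-t_*(e)$ only inwards and $t=t_*(e)$ only outwards, since $de/dt=0$ there. So if $e$ and $e^+$ are non-zero, this map sends the data at the beginning of a swing to the data at its end. The next swing has sign $\varsigma'=\varsigma\,\mathrm{sgn}(e^+)$ and initial data
\begin{equation}\label{next}
\big(e^+,\ \Omega^+,\ \vartheta^++2t_*(e^+)\Omega^++(\varsigma+\varsigma')\pi w\big).
\end{equation}
We put $\psi=\gamma_0\cdot\vartheta$.

\begin{lemma}\label{split}
Let $\Omega\in\mathcal U$ and $e=0$, and replace $\mu'$ with $0$ in $P$. Then, in $C^1$ with respect to $\psi$,
\[ e^+=A\big(\sin\psi+O^*(\mu)\big),\qquad|A|\asymp\mu\nu e^{-\tau\nu}. \]
\end{lemma}

\begin{proof}
In this case~(\ref{ode}) reduces to a system for $(e,\nu,\psi)$, and
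\[ P=\mu\,G(t,e)\cos\big(\psi+\nu t+\alpha(\varphi(t,e)-\pi)\big), \]
where $G$ is even in $t$ and $\alpha=\varsigma\gamma_0\cdot w$ is bounded. The first-order term of $e^+$ in $\mu$ is $A\sin\psi$, with
\[ A=-\mu\nu\int_\R G(t,0)\,e^{i\alpha(\varphi_0(t)-\pi)+i\nu t}\,dt. \]
We move the contour slightly above $\im t=\tau$. By Lemma~\ref{poles} we meet a single simple pole, and this gives the size of $A$.

Along the solutions, $e=O^*(\mu)$. So replacing $P$ with its Taylor polynomial of degree $j_1$ in $e$ changes $e^+$ by $O^*(\mu^{j_1})=O^*(\mu A)$ in $C^1$. For $j_0$ large, the coefficients of $e^{\pm i(\psi+\nu t)}$ in this polynomial are holomorphic and $O^*(1)e^{-2|t|}$ on $|\im t|\leq\tau-1/K$.

For complex $\psi$ with $|\im\psi|\leq\nu(\tau-1/K)$, integrate the truncated system along the line $\im t=-\im\psi/\nu$. On this line $\im(\psi+\nu t)$ remains $O^*(\mu)(1+|t|)$, so the vector field remains $O^*(\mu)e^{-|t|}$. By Cauchy's theorem, a small shift of the line does not change the result. Thus $e^+-A\sin\psi$ extends holomorphically to this strip, where it is periodic and $O^*(\mu^2)$. Its Fourier series shows that on the real axis it equals a constant plus $O^*(\mu^2e^{-\tau\nu})$, in $C^1$.

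It remains to bound the constant. The system is invariant under $(t,\psi)\mapsto(-t,-\psi)$. So a solution with $\psi=0$ at $t=0$ has the same $(e,\nu)$ at $t=\pm\infty$. By the inverse function theorem, there is such a solution with the given $(e,\nu)$ at $-\infty$. Hence $e^+$ vanishes at some $\psi=O^*(\mu)$, and the constant is $O^*(\mu A)$.
\end{proof}

Restoring $\mu'$ changes the map by $O^*(\mu')=O^*(\mu A)$ in $C^1$. Let $Z$ be the orthogonal projection of $\Omega$ on $E$. Only the term in $\mu'$ acts on $Z$. So for $|e|\leq\mu$,
\begin{equation}\label{kick}
Z^+-Z=-\frac{\mu'}{|k|^2}\big(\nabla_E\cL^\varsigma(\vartheta)+O^*(\mu)\big),\qquad\cL^\varsigma(\vartheta)=\sum_{\gamma\in\mathcal G}c_\gamma^\varsigma\cos(\gamma\cdot\vartheta),
\end{equation}
where $\nabla_E$ is the gradient along $E$ and
\[ c_\gamma^\varsigma=\int_\R\Big(\dot\varphi_0\sin\frac{\varphi_0}2\Big)^{2j_0}\mathcal F(\varphi_0-\pi)\,e^{i\varsigma(\gamma\cdot w)(\varphi_0-\pi)+i(\gamma\cdot\Omega)t}\,dt. \]
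These coefficients are real and bounded. As $\#\mathcal G=O(1/\eta)$ and $K=o(1/\eta)$, we have $|\nabla\cL^\varsigma|\leq\eps^{-1}$ and $|\nabla^2\cL^\varsigma|\leq\eps^{-3/2}$. Let $\Sigma_0=\{\vartheta\in\Sigma\;|\;\psi=0\}$, a $d$-dimensional torus parallel to $E$.

\begin{lemma}\label{push}
For each $\Omega\in\mathcal U$ and each unit vector $\xi\in E$, there is $\vartheta_\xi\in\Sigma_0$ such that $-\xi\cdot\nabla_E(\cL^++\cL^-)(\vartheta_\xi)\geq\eta$.
\end{lemma}

\begin{proof}
For all $\gamma\in\mathcal G$ we have $\gamma\cdot w=O(\ell)$. Take $\gamma$ from Lemma~\ref{span}. The kernel $\mathcal F$ concentrates on a scale $o(1/\ell)$, so $c_\gamma^\pm\geq c>0$.

A vector $\gamma'\neq\gamma$ of $\pm\mathcal G$ which gives the same Fourier mode on $\Sigma_0$ has the form $\gamma+j\gamma_0+j'k$. The definition of $\mathcal G$ forces $j\neq0$, so $|\gamma'\cdot\Omega|\geq\nu-\ell\geq cK$. A fixed shift of the contour then gives $c^\pm_{\gamma'}=O(e^{-cK})$.

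Thus $\xi\cdot\nabla_E(\cL^++\cL^-)$ has mean zero on $\Sigma_0$, and has a Fourier coefficient of modulus at least $cK^{1-d}\gg\eta$. Its minimum is therefore less than $-\eta$.
\end{proof}

\paraga We next show that the durations and the signs of the swings can be prescribed. We fix the energy level on which $|\Omega|=|\Omega(r)|$ when $e=0$. An \emph{arc} is a $C^1$ curve of initial data of swings of a given sign in this level, parametrized by $\psi\in[-\sqrt\mu,\sqrt\mu]$, such that
\[ 0<|e|\leq\exp(-K^2),\qquad\Big|\frac{de}{d\psi}\Big|+\Big|\frac{d\Omega}{d\psi}\Big|\leq\exp(-K^2),\qquad\Big|\frac{d\vartheta}{d\psi}\Big|\leq\frac1\eps. \]
Its \emph{centre} is the value of $(\Omega,\vartheta)$ at $\psi=0$.

\begin{lemma}\label{step}
Consider an arc of sign $\varsigma$ and centre $(\Omega,\vartheta)$, with $\Omega\in\mathcal U$. Let $\varsigma'=\pm1$, let $K^3\leq u=O^*(1)$, and put $\Theta=u\Omega+(\varsigma+\varsigma')\pi w$. Assume that $\gamma_0\cdot\Theta\in2\pi\Z+O^*(\mu)$. Then the image of the arc under~(\ref{next}) contains an arc of sign $\varsigma'$, on which $|2t_*(e)-u|\leq1$. Its centre is $(\Omega,\vartheta+\Theta)+O^*(\mu)$, and the change of $Z$ between the two centres is given by~(\ref{kick}).
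\end{lemma}

\begin{proof}
By Lemma~\ref{split}, $e^+=A(\sin\psi+O^*(\mu))$ in $C^1$ along the arc, with $|A|\geq e^{-CK}$. So $e^+$ is monotone, vanishes at some $\psi=O^*(\mu)$, and takes all values of modulus at most $\sqrt\mu|A|/2$.

On the side where $e^+$ has sign $\varsigma\varsigma'$, take $u'=2t_*(e^+)\in[u-1,u+1]$ as a parameter. On this piece, $e^+$ and $de^+/du'$ are $O(e^{-cK^3})$. Hence so are the derivatives of $\psi$, $\Omega^+$ and $\vartheta^+$ with respect to $u'$. The new phase in~(\ref{next}) therefore has derivative $\Omega^++o(1)$, and equals $\vartheta+\Theta+O^*(\mu)$ at $u'=u$. Since $\gamma_0\cdot\Omega^+\asymp K$, the image contains the required arc.
\end{proof}

Combining such steps, we can move $Z$ in any direction.

\begin{lemma}\label{block}
Consider an arc of sign $+1$ whose centre has $\Omega$ within $\eps/2$ of the path, and a unit vector $\xi\in E$. By $O^*(1)$ applications of Lemma~\ref{step}, one reaches an arc of sign $+1$ such that the total change $\Delta Z$ satisfies
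\[ \xi\cdot\Delta Z\geq\mu',\qquad\Delta Z=O^*(\mu'). \]
\end{lemma}

\begin{proof}
Let $(\Omega,\vartheta)$ be the centre. Over $O^*(1)$ steps, the accumulated errors in $\Omega$ and $\vartheta$ are $O^*(\mu)$. By Dirichlet's theorem there is $u_0\in(2\pi/\nu)\Z$, with $q^{d+2}\leq u_0=O^*(1)$, such that $u_0\Omega$ is within $q^{-d-3}$ of $2\pi\cZ^*$. By~(\ref{dense}) there is $j\leq q^d$ with $\vartheta+2\pi jqw=\vartheta_\xi+O(1/q)$.

First make $jq$ steps with $\varsigma'=\varsigma=+1$. In all but the last, take an admissible $u\in[K^3,K^3+1]$. Choose the last value so that the sum is $u_0$. It is admissible because $u_0\nu+2\pi jq\,\gamma_0\cdot w\in2\pi\Z$. The phase is now $\vartheta_\xi+O(1/q)$.

Then make $2q^{d+2}$ steps with $\varsigma'=-\varsigma$ and $u=u_0$. During these the phase remains $\vartheta_\xi+O(1/q)$. By~(\ref{kick}) and Lemma~\ref{push},
\[ \xi\cdot\Delta Z\geq\frac{\mu'}{|k|^2}\Big(\frac12q^{d+2}\eta-2q^{d+1}\eps^{-1}\Big)\geq\mu'.\qedhere \]
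\end{proof}

\paraga We are now ready to conclude.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The lower bound is Theorem~\ref{thmA} with $m=M=1$.

For the upper bound, mark $O^*(1)$ points along the projection of the path on $E$, including its ends, at successive distances at most $\eps^2$. Start with an arc whose centre has $\Omega=\Omega(\delta\rho)+O(\eps^\infty)$. Apply Lemma~\ref{block} repeatedly, with $\xi$ pointing towards the next marked point, until $Z$ is within $\eps^2$ of it. Then pass to the following point. Each application decreases the distance by at least $\mu'/2$.

Throughout, $Z$ stays within $3\eps^2$ of the projection of some $\Omega(r)$. Conservation of energy then gives $\nu^2-(\gamma_0\cdot\Omega(r))^2=O(\eps^{3/2})$. Since $\nu$ changes by $O^*(\mu)$ at each step, it stays positive, and $\Omega$ stays within $o(\eps)$ of the path. So the process reaches the end of the path, after $O^*(1/\mu')$ swings of duration $O^*(1)$.

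Each arc lies in the image of the previous one, so there is a solution passing through all of them. Along it $I=|k|\eta\,\Omega+O(\eta)$. It thus starts within $\rho$ of $I_*$, and its action changes by $(1+\delta)\rho\,o_*+o(\rho)$. Therefore
\[ \log T(\eps,\rho)\leq\big((1+4\delta)s+2\delta+o(1)\big)K. \]
As $\delta$ is arbitrary, the first assertion follows.

Finally, let $\cZ=\Z^n$ and $s\geq6$, and let $I_c$ lie on the last coordinate axis. Denote by $\mathbf e_1,\dots,\mathbf e_n$ the canonical basis. By Lemma~\ref{asymp}, $\Upsilon=v(s)$ is attained for $k=\mathbf e_1$ and $z=\mathbf e_n$. Passing to supremum norms can only increase the drift time, so the lower bound persists. In the construction, take $l_j=\mathbf e_{j+1}$. The vectors of $\mathcal G$ then have $\ell^1$-norm at most $K+O(1)$, so $|H-h|\leq\eps$ also holds on the strip $\max_j|\im\theta_j|<s$. Moreover $o_*=\pm\mathbf e_{n-1}+o(1)$, so the drift exceeds $\rho$ in the supremum norm. The upper bound therefore persists as well.
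\end{proof}

\end{document}
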